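\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[breaklinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{examp}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cv}{\mathsf{C}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\eps}{\varepsilon}
\newcommand{\near}{E^{\mathrm{near}}}
\newcommand{\far}{E^{\mathrm{far}}}

\title{Restricted isometries of order $m^{5/7-\gamma}$\\ from polylogarithmically many random bits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

A random $m\times N$ matrix nearly preserves the length of all $k$-sparse vectors for $k$ almost as large as $m$. Constructions that avoid randomness fall well short of this. The best one, due to K\"ummerle and Mixon, reaches $k=m^{2/3-o(1)}$, and to our knowledge no larger exponent was known even with polylogarithmically many random bits, or with quasi-polynomial time. We reach the exponent $5/7$ in both of these models. For every fixed $\gamma>0$ we construct restricted isometries with $k\ge m^{5/7-\gamma}$, whose aspect ratio $m/N$ and isometry constant are smaller than any prescribed negative power of $\log N$. The construction runs in polynomial time and uses $(\log N)^{O(1)}$ random bits. Its success can be certified, so it also gives a deterministic algorithm running in time $\exp((\log N)^{O(1)})$. No unproved hypothesis is used. We do not obtain deterministic polynomial time: one ingredient, a sign matrix of polylogarithmic size, is checked by exhaustive search.

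\section{Introduction}

A matrix $A\in\R^{m\times N}$ has the \emph{restricted isometry property} of order $k$ with constant $\delta$, written $(k,\delta)$-RIP, if
\[
(1-\delta)\|x\|^2\le\|Ax\|^2\le(1+\delta)\|x\|^2
\]
for all $x\in\R^N$ with at most $k$ nonzero entries. Cand\`es and Tao \cite{CT05} introduced this property as a sufficient condition for sparse recovery. For constant $\delta$, a random sign matrix has it with $k$ of order $m/\log(N/m)$ \cite{BDDW08}.

Producing such matrices without randomness is a central open problem of compressed sensing \cite{Tao07}. Bounds on the inner products between columns stop at $k\approx\sqrt m$. Bourgain, Dilworth, Ford, Konyagin and Kutzarova \cite{BDFKK11} reached $m^{1/2+\eps_0}$ for a small constant $\eps_0>0$. K\"ummerle and Mixon \cite{KM26} recently reached $m^{2/3-o(1)}$, with $m/N\to0$ and $\delta\to0$. Beyond this exponent, the constructions we know of use at least $k$ random bits and come with no quasi-polynomial certificate. This leaves two questions.
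\begin{itemize}
\item Can the exponent $2/3$ be exceeded with only $(\log N)^{O(1)}$ random bits?
\item Can it be exceeded deterministically in quasi-polynomial time?
\end{itemize}
We answer both in the affirmative.

\begin{theorem}\label{thm:main}
Fix $\gamma\in(0,1)$ and $c\ge1$. There is an algorithm which, for every $N$ in an explicit infinite sequence, uses $(\log N)^{O(1)}$ random bits, runs in time $N^{O(1)}$, and outputs a rational $m\times N$ matrix with $m\le N/(\log N)^c$. With probability $1-N^{-\Omega(1)}$ this matrix has the $(k,\delta)$-RIP with
\[
k\ge N^{5/7-\gamma}\qquad\text{and}\qquad\delta\le(\log N)^{-c}.
\]
\end{theorem}

\begin{theorem}\label{thm:det}
Matrices with the same parameters can be constructed deterministically in time $\exp((\log N)^{O(1)})$.
\end{theorem}

These theorems do not settle the full problem, which asks for deterministic polynomial time and for $k$ close to $m$. For deterministic polynomial time, the exponent of \cite{KM26} remains the best we know.

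\subsection{Our Contributions}
\begin{itemize}
\item The exponent $5/7$ with polylogarithmically many random bits (Theorem~\ref{thm:main}), and deterministically in quasi-polynomial time (Theorem~\ref{thm:det}).
\item A fourth-moment estimate showing that certain orthogonal matrices spread out every vector whose support is evenly distributed over three coordinate projections (Lemma~\ref{lem:four}). The exponent $5/7$ comes from this estimate.
\item A way to pass from evenly distributed supports to all supports while losing only polylogarithmic factors (Section~\ref{sec:construction}). The sparse vector itself supplies the seed of the hash function that distributes it.
\end{itemize}

\subsection{Informal Statement of Results and Our Techniques}

Our basic object is a frame $\Phi$, a union of orthonormal bases of $\R^{Y\times Z\times W}$, where
\[
|Y|=|Z|=q^2,\qquad|W|=q^3,\qquad N\approx q^7,\qquad k\approx q^5 .
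\]
Most pairs of these bases are related by a matrix $I_Y\otimes O\otimes H$. Here $O$ behaves like a random orthogonal matrix and $H$ behaves like a Fourier transform.

Suppose that a unit vector has $k$ entries of equal size, and that its support is \emph{balanced}: it is evenly distributed over the values of $y$, of $(y,z)$ and of $(y,w)$. Expand the fourth moment of its image as a sum over quadruples of support points. A quadruple contributes only if its points share $y$ and satisfy $w_1+w_2+w_3+w_4=0$. There are about $q^{11}$ of these, and cancellation in $O$ makes a typical contribution about $k^{-2}q^{-6}$. So the fourth moment is about $q^{-5}$, and the image has little mass on any set of much fewer than $q^5$ coordinates. Hence distinct bases hardly interact on such a vector.

\medskip\noindent{\bf From balanced supports to all supports.}
It is natural to stack $g$ copies of $\Phi$ with differently permuted columns, so that each support is balanced for most copies. This does not work by itself. To compress by a factor $L$ overall, each copy must compress by $gL$, so it can multiply squared lengths by $gL$. A single bad copy has weight $1/g$ and can therefore cause an error of $L$. We need two further ideas.

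First, we choose $\Phi$ so that on \emph{all} sparse vectors, balanced or not, it gains a factor $\eps$ over this worst case. One bad copy then costs only $\eps L$.

Second, we arrange that each coordinate is bad for essentially one copy. Explicit hash families with so few bad seeds are not available. Instead, each copy partitions the coordinates into blocks of polylogarithmic size. A peeling argument shows that, after each coordinate is excused from one copy, every block holds few support points. We then apply a small sign matrix $F$ to every block. It spreads a sparse block over its outputs, and we use the index of the output as the seed of a hash function. The vector thus tries out many seeds, while the number of rows grows only by the aspect ratio of $F$. A hash family with a small \emph{fraction} of bad seeds is now enough.

\subsection{Related Work}

Besides \cite{BDFKK11,KM26}, there is a construction beyond $\sqrt m$ by Bandeira, Mixon and Moreira \cite{BMM17}, conditional on a conjecture about Paley graphs. Bandeira, Fickus, Mixon and Moreira \cite{BFMM16} study the number of random bits, and obtain nearly optimal matrices from $O(k\log k\log N)$ of them. Sampling a random matrix and then checking it does not appear to give Theorem~\ref{thm:det}. The certification algorithm of Ding, Kunisky, Wein and Bandeira \cite{DKWB21} takes time $\exp(\tilde O(k^2/m))$, and they give evidence that this is optimal. At our sparsity it is about $\exp(m^{3/7})$.

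Several of our tools come from work on Euclidean subspaces of $\ell_1$. Lemma~\ref{lem:weak} is a variant of Indyk's construction \cite{Indyk07}, which alternates extractors with mutually unbiased bases. We need a version in which all the bases are convolutions with quadratic phases. Imposing a small inner object along the blocks of an expander is the method of Guruswami, Lee and Razborov \cite{GLR10}. Using one part of a source as the seed for another part is familiar from the zig-zag constructions \cite{CRVW02}. Counting additive quadruples to prove cancellation is also a step in \cite{BDFKK11}.

\subsection{Preliminaries}\label{sec:prelim}

Norms are Euclidean or spectral unless indicated, and logarithms are binary. Fix $\gamma$ and $c$, and put $\alpha=\gamma/100$ and $M=\lceil1/\alpha\rceil$. Let $\mu$ be a large even integer, and set
\[
q=2^{M\mu},\qquad Y=Z=\F_2^{2M\mu},\qquad W=\F_2^{3M\mu},\qquad X=Y\times Z\times W,\qquad k=\lfloor q^{5-\gamma}\rfloor .
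\]
Asymptotic statements refer to $q\to\infty$, and implied constants may depend on $\gamma$ and $c$. A quantity is \emph{polylogarithmic} if it is at most $(\log q)^{O(1)}$. If $x$ is a function on a finite set with values in a Euclidean space, we write
\[
\tp_D(x)=\max_{|S|\le D}\ \sum_{a\in S}\|x(a)\|^2 .
\]

\noindent{\bf Convolutions.} For $G=\F_2^e$ and $\phi:G\to\{\pm1\}$, let $\cv[\phi]$ be the matrix
\[
\cv[\phi](a,a')=\frac1{|G|}\sum_{\xi\in G}\phi(\xi)(-1)^{\xi\cdot(a+a')} .
\]
It is symmetric and orthogonal, and $\cv[\phi]\cv[\psi]=\cv[\phi\psi]$. Its fourth-order kernel is
\begin{equation}\label{eq:kernel}
K_\phi(a_1,\dots,a_4):=\sum_{a\in G}\prod_{i=1}^4\cv[\phi](a,a_i)
=\frac1{|G|^3}\sum_{\xi_1+\dots+\xi_4=0}\ \prod_{i=1}^4\phi(\xi_i)(-1)^{\xi_i\cdot a_i}.
\end{equation}

\noindent{\bf Condensers.} We use the lossless condenser of Guruswami, Umans and Vadhan \cite{GUV09}, in the $\F_2$-linear form due to Cheraghchi \cite{Cher10} (see also \cite{CI17}).

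\begin{fact}\label{fact:guv}
There is a constant $C_\alpha$ with the following property. Given integers $1\le h\le e$ and $\eta\in(0,1/2)$, one can construct in time $(e/\eta)^{O(1)}$ linear maps $\Gamma_\tau:\F_2^e\to\F_2^{e'}$, indexed by at most $(e/\eta)^{C_\alpha}$ seeds $\tau$, such that
\[
h\le e'\le(1+\alpha)h+C_\alpha\log(e/\eta)
\]
and $\E_\tau|\Gamma_\tau(S)|\ge(1-\eta)2^h$ for every $S\subseteq\F_2^e$ of size $2^h$. The number of seeds is a power of two.
\end{fact}

Call a probability distribution \emph{$h$-spread} if it gives every point mass at most $2^{-h}$. The following standard consequence is proved in the appendix.

\begin{claim}\label{cl:spread}
If $p$ is $h$-spread, then the total variation distance from the image of $p$ under $\Gamma_\tau$ to the set of $h$-spread distributions is at most $\eta$ on average over $\tau$.
\end{claim}

The paper is organized as follows. Section~\ref{sec:frame} constructs $\Phi$ and bounds it on all sparse vectors. Section~\ref{sec:balanced} treats balanced vectors and the permutations that produce them. Section~\ref{sec:construction} proves the two theorems. Section~\ref{sec:app} applies them to sparse recovery, and Section~\ref{sec:ex} gives examples that explain the design.

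\section{A Frame with a Weak Bound on All Sparse Vectors}\label{sec:frame}

Throughout this section, $\eps\in(0,1)$ and $1/\eps$ is polylogarithmic.

\begin{lemma}\label{lem:weak}
Let $G=\F_2^e$ be $Z$ or $W$. One can construct in time $q^{O(1)}$ a list of polynomials $Q_r:G\to\F_2$ of degree at most two, whose length is a polylogarithmic power of two, such that
\[
\E_r\ \tp_D\big(\cv[(-1)^{Q_r}]\,x\big)\le\frac\eps2\,\|x\|^2,\qquad D=|G|^{1-2\alpha},
\]
for every function $x$ from $G$ to a Euclidean space.
\end{lemma}

\begin{proof}
Let $1/\eta$ be the least power of two that is at least $40/(\alpha\eps)$, and assume $\|x\|=1$.

We first describe a basic step. Let $V\subseteq G$ be a subspace of even dimension $v\ge2\log(1/\eta)$. Identify the dual of $V$ with $\F\times\F$, where $\F$ is the field of order $2^{v/2}$. For $1/\eta$ distinct values $\lambda\in\F$, let $B_\lambda$ act on each coset of $V$ as the convolution with multiplier $(-1)^{\mathrm{Tr}(\lambda\xi\xi')}$, $(\xi,\xi')\in\F\times\F$. As an operator on $G$, it has the form $\cv[(-1)^Q]$ with $\deg Q\le2$.

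For $\lambda\ne\lambda'$, the entries of $B_\lambda B_{\lambda'}$ within a coset are $\pm2^{-v/2}$. Let $S_\lambda$ be subsets of one coset $V'$ with $\sum_\lambda|S_\lambda|\le2^{v/2}$. By Gershgorin's theorem, the rows of the $B_\lambda$ indexed by the $S_\lambda$ have a Gram matrix of norm at most $2$. Hence
\begin{equation}\label{eq:mub}
\E_\lambda\|(B_\lambda x)_{S_\lambda}\|^2\le2\eta\,\|x_{V'}\|^2 .
\end{equation}
Taking $V=G$ gives $\E_\lambda\tp_{2^h}(B_\lambda x)\le2\eta$ for $h=e/2-\log(1/\eta)$.

Now let $h<(1-2\alpha)e$ be a positive integer, and apply Fact~\ref{fact:guv}. For large $q$, each $\Gamma_\tau$ has a kernel of dimension at least $\alpha e$. Choose a subspace $V_\tau$ of this kernel of dimension $v=2\lfloor\alpha e/2\rfloor$, and let $B_{\tau,\lambda}$ be the corresponding operators. Put $h'=h+v/2-2\log(1/\eta)$, so that $h'\ge h+\alpha e/3$. We claim that
\begin{equation}\label{eq:stage}
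\E_{\tau,\lambda}\,\tp_{2^{h'}}(B_{\tau,\lambda}x)\le\tp_{2^h}(x)+4\eta .
\end{equation}

Let $S_{\tau,\lambda}$ be sets of size at most $2^{h'}$. Call a coset $V'$ of $V_\tau$ \emph{crowded} if $\sum_\lambda|S_{\tau,\lambda}\cap V'|>2^{v/2}$. For each $\tau$ there are at most $\eta2^h$ crowded cosets. The other cosets contribute at most $2\eta$ in total, by \eqref{eq:mub}.

The crowded cosets contribute at most the mass that $x$ puts on them. The points with $\|x(a)\|^2>2^{-h}$ carry mass at most $\tp_{2^h}(x)$. On the remaining points, $\|x(\cdot)\|^2$ is dominated by an $h$-spread distribution $p$. The map $\Gamma_\tau$ takes at most $\eta2^h$ values on the crowded cosets, so by Claim~\ref{cl:spread} their expected $p$-measure is at most $2\eta$. This proves \eqref{eq:stage}.

Apply the first step and then \eqref{eq:stage} repeatedly, with independent indices. After at most $\lceil3/\alpha\rceil$ repetitions we have $h\ge(1-2\alpha)e$, and the accumulated error is at most $20\eta/\alpha\le\eps/2$. Multipliers multiply under composition, so each composite is of the required form.
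\end{proof}

Let $r\in[R]$ range over pairs consisting of one member $Q^Z_r$ of the list for $Z$ and one member $Q^W_r$ of the list for $W$. Let $J$ be a polylogarithmic power of two. For each $j\in[J]$ fix a function $\chi_j:Z\to\{\pm1\}$ and a polynomial $P_j:W\to\F_2$ of degree at most two. These are arbitrary for now. Define
\[
U_{j,r}=I_Y\otimes\cv\big[\chi_j(-1)^{Q^Z_r}\big]\otimes\cv\big[(-1)^{P_j+Q^W_r}\big],\qquad
\Phi_j=[U_{j,1}|\cdots|U_{j,R}],\qquad\Phi=[\Phi_1|\cdots|\Phi_J].
\]
The rows of $\Phi$ are indexed by $X$ and its columns by $\Omega=[J]\times[R]\times X$. Write
\[
\Phi^{\mathsf T}\Phi=I+\near+\far,
\]
where $\near$ consists of the blocks $U_{j,r'}U_{j,r}$ with $r\ne r'$, and $\far$ consists of the blocks $U_{j',r'}U_{j,r}$ with $j\ne j'$. Since $I+\near=\bigoplus_j\Phi_j^{\mathsf T}\Phi_j$, we have $\|\near\|\le R$.

\begin{lemma}\label{lem:frame}
If $x\in\R^\Omega$ has at most $k$ nonzero entries, then $|x^{\mathsf T}\far x|\le\eps JR\,\|x\|^2$.
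\end{lemma}

\begin{proof}
Let $D_Z=|Z|^{1-2\alpha}$ and $D_W=|W|^{1-2\alpha}$, so that $D_ZD_W\ge k$. Take $f\in\R^{Z\times W}$ and sets $S_r\subseteq Z\times W$ of size at most $k$. Apply $\cv[(-1)^{Q_r^W}]$ to $f$ to get $f'$, and then $\cv[(-1)^{Q^Z_r}]$ to get $f''$.

At most $D_W$ values of $w$ occur in more than $D_Z$ points of $S_r$. The second operator preserves the mass at each $w$. So these values contribute at most $\tp_{D_W}(f')$ to $\|f''_{S_r}\|^2$, where $f'$ is viewed as a function from $W$ to $\R^Z$. The other values contribute at most $\sum_w\tp_{D_Z}(f''(\cdot,w))$. Two applications of Lemma~\ref{lem:weak} give $\E_r\|f''_{S_r}\|^2\le\eps\|f\|^2$.

The factors involving $\chi_j$ and $P_j$ are orthogonal, do not depend on $r$, and may be applied first. Summing over $y$, we obtain
\[
\sum_r\|(U_{j,r}f)_{S_r}\|^2\le\eps R\|f\|^2
\]
for all $f\in\R^X$ and all sets $S_r\subseteq X$ of size at most $k$. By duality, the part $x_j$ of $x$ indexed by $j$ satisfies $\|\Phi_jx_j\|^2\le\eps R\|x_j\|^2$. Therefore $x^{\mathsf T}\far x=\|\sum_j\Phi_jx_j\|^2-\sum_j\|\Phi_jx_j\|^2$ is a difference of two numbers in $[0,\eps JR\|x\|^2]$.
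\end{proof}

\section{Cancellation on Balanced Vectors}\label{sec:balanced}

\begin{definition}
Put $\Lambda=q^{11\alpha}$ and let $1\le\nu\le k$. A set $I\subseteq X$ with $|I|\le\nu$ is \emph{$\nu$-balanced} if it contains
\begin{itemize}
\item at most $\Lambda\max(1,\nu/q^2)$ points with any given $y$,
\item at most $\Lambda\max(1,\nu/q^4)$ points with any given $(y,z)$, and
\item at most $\Lambda$ points with any given $(y,w)$.
\end{itemize}
\end{definition}

\subsection{The fourth moment}

Every block of $\far$ has the form $I_Y\otimes\cv[\phi]\otimes\cv[\psi]$, where
\[
\phi=\chi_j\chi_{j'}(-1)^{Q_r^Z+Q_{r'}^Z},\qquad\psi=(-1)^{P_j+P_{j'}+Q_r^W+Q_{r'}^W},\qquad j\ne j' .
\]
Let $\mathrm{pair}(z_1,\dots,z_4)\in\{0,1,3\}$ be the number of ways to split the four indices into two pairs with equal entries in each pair. We impose the following condition.

\medskip\noindent{\bf Condition (K).} For all such $\phi,\psi$ and all arguments,
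\[
|K_\phi(z_1,\dots,z_4)|\le q^{\alpha-3}+q^{-2}\,\mathrm{pair}(z_1,\dots,z_4),\qquad
|K_\psi(w_1,\dots,w_4)|\le q^{\alpha-3}\,\mathbf 1[w_1+\dots+w_4=0].
\]

\begin{lemma}\label{lem:K}
The $\chi_j$ and $P_j$ can be sampled with polylogarithmically many random bits so that {\rm(K)} holds with probability $1-q^{-\Omega(1)}$.
\end{lemma}

\begin{proof}
Fix an even integer $u\ge10/\alpha$. Choose the $\chi_j$ independently, each from a $4u$-wise independent family of uniform signs. This takes $O(\log q)$ bits for each $j$. Each $\phi$ is then $4u$-wise independent too.

In the sum \eqref{eq:kernel}, either the four frequencies are distinct or they form two equal pairs. The terms of the second kind add up to
\[
|Z|^2\,\mathrm{pair}(z_1,\dots,z_4)-2|Z|\,\mathbf 1[z_1+\dots+z_4=0].
\]
The terms of the first kind form a homogeneous multilinear polynomial of degree four in the values of $\phi$. It has at most $|Z|^3/24$ monomials, with coefficients at most $24$ in absolute value. Its $u$-th moment is the same as for independent signs. The Bonami inequality \cite{OD14} says that $\|f\|_u\le(u-1)^2\|f\|_2$ for polynomials $f$ of degree four, so its $L_u$ norm is $O(|Z|^{3/2})=O(q^3)$. It therefore exceeds $q^{3+\alpha}/2$ in absolute value with probability $O(q^{-10})$. A union bound over the $q^8$ arguments and the polylogarithmically many $\phi$ gives the first inequality.

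Let the $P_j$ have independent uniform coefficients. This takes $O(\log^2q)$ bits for each $j$. Write $\psi=(-1)^Q$. The form $\beta(a,a')=Q(a+a')+Q(a)+Q(a')+Q(0)$ is a uniformly random alternating bilinear form. Each $a\ne0$ lies in its radical with probability $2/|W|$, so the radical has expected size at most $3$. With probability $1-q^{-\Omega(1)}$, all the radicals have size at most $q^\alpha$.

In \eqref{eq:kernel}, write the frequencies as $\xi,\ \xi+a,\ \xi+a',\ \xi+a+a'$. The product of the four values of $\psi$ is $(-1)^{\beta(a,a')}$. Summing over $\xi$ gives a factor $|W|\,\mathbf 1[w_1+\dots+w_4=0]$. Summing over $a'$ gives a factor $|W|$ and restricts $a$ to at most one coset of the radical. This proves the second inequality.
\end{proof}

\begin{lemma}\label{lem:four}
Assume {\rm(K)}, and let $U$ be a block of $\far$. Suppose that $f\in\R^X$ is supported on a $\nu$-balanced set and $\|f\|_\infty\le\nu^{-1/2}$. Then $\|(Uf)_S\|\le q^{-\gamma/8}$ for every $S\subseteq X$ with $|S|\le k$.
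\end{lemma}

\begin{proof}
Let $n_1$ count the ordered quadruples of support points that share their $y$ and satisfy $w_1+\dots+w_4=0$. Let $n_2$ count those that also satisfy $z_1=z_2$ and $z_3=z_4$. Expanding the fourth power and using (K),
\[
\|Uf\|_4^4\le\nu^{-2}q^{\alpha-3}\big(q^{\alpha-3}n_1+3q^{-2}n_2\big).
\]
Choose the four points in order. For $n_1$, the first three determine the pair $(y,w)$ of the fourth. For $n_2$, they determine the fourth point entirely. As $1\le\nu\le q^5$, we get
\begin{align*}
n_1&\le\Lambda^3\,\nu\max(1,\nu/q^2)^2\le\Lambda^3\nu^2q,\\
n_2&\le\Lambda^2\,\nu\max(1,\nu/q^4)\max(1,\nu/q^2)\le\Lambda^2\nu^2 .
\end{align*}
Hence $\|Uf\|_4^4\le4q^{35\alpha-5}$. By the Cauchy--Schwarz inequality,
\[
\|(Uf)_S\|^4\le k\|Uf\|_4^4\le4q^{35\alpha-\gamma}\le q^{-\gamma/2}. \qedhere
\]
\end{proof}

\subsection{Permutations that balance every support}

\begin{lemma}\label{lem:hash}
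Let $1/\eta$ be polylogarithmic. One can construct in time $q^{O(1)}$ permutations $\pi_\sigma$ of $X$, $\sigma\in[t]$, where $t$ is a polylogarithmic power of two, with the following property. Whenever $I\subseteq X$ and $|I|\le\nu\le k$, there are subsets $I_\sigma\subseteq I$ such that every $\pi_\sigma(I_\sigma)$ is $\nu$-balanced and $\E_\sigma|I\setminus I_\sigma|\le\eta|I|$.
\end{lemma}

\begin{proof}
Split a point of $X$ into $7M$ pieces of $\mu$ bits. Put $\kappa=\lfloor(1-2\alpha)\mu\rfloor$ and $\eta'=\eta/(28M)$. Apply Fact~\ref{fact:guv} with input length $(7M-1)\mu$, entropy $\kappa$ and error $\eta'$. For large $q$ its outputs fit in $\mu$ bits, and we pad them with zeros.

To \emph{refresh} a piece $a$, replace it by $a+\Gamma_\tau(\bar a)$, where $\bar a$ consists of all the other pieces. This is a permutation of $X$. The permutation $\pi_\sigma$ refreshes the pieces of $y$, then those of $w$, and then those of $z$. The seed $\sigma$ lists an independent seed $\tau$ for each step.

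Consider one step, and let $\mathcal C$ be a set of at least $2^{2\mu}/\eta'$ points that is fixed before its seed is drawn. Group these points by the old value of $a$. The groups of size less than $2^\kappa$ hold at most an $\eta'$ fraction of $\mathcal C$. Claim~\ref{cl:spread} applies to $\bar a$ in each of the other groups. So for a uniform point of $\mathcal C$, the law of the new piece is at expected distance at most $2\eta'$ from a $\kappa$-spread distribution. The values of probability more than $2^{1-\kappa}$ have total probability at most twice this distance. Thus, apart from an expected $4\eta'$ fraction, each point of $\mathcal C$ shares its new piece with at most $2^{1-\kappa}|\mathcal C|$ points of $\mathcal C$.

Apply this to the cells of the current image of $I$, defined as follows. While refreshing $y$ and $w$, a cell consists of the points that agree on all pieces refreshed so far. While refreshing $z$, it consists of the points that agree on $y$ and on the pieces of $z$ refreshed so far. Let $I_\sigma$ consist of the points that are never exceptional. Then $\E_\sigma|I\setminus I_\sigma|\le28M\eta'|I|=\eta|I|$.

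For a point of $I_\sigma$, a cell determined by $j\le5M$ refreshed pieces has size at most
\[
\max\big(2^{j(1-\kappa)}\nu,\ 2^{2\mu}/\eta'\big)\le\Lambda\max\big(1,\nu2^{-j\mu}\big).
\]
Here we used $2^{j(1-\kappa)}\le2^{10M}q^{10\alpha}2^{-j\mu}$ and $2^{2\mu}\le q^{2\alpha}$. A piece never changes after it has been refreshed. The cases $j=2M,\,4M,\,5M$ are the three conditions for balance.
\end{proof}

\section{The Construction}\label{sec:construction}

\subsection{The Algorithm}

Let $C_0$ and $C_1$ be sufficiently large absolute constants. We choose the parameters in the following order. Each of $L,b,g,n$ is the least power of four that satisfies its inequality.
\begin{enumerate}
\item $L\ge(8\log q)^c$, \ $b\ge C_1L^2$, \ and $\eps=1/(100\,bL^2)$.
\item $R$ is given by Section~\ref{sec:frame} for this $\eps$. Then $g\ge C_1R^2L^2\log q$ and $J=gbL/R$.
\item $\eta=1/(g\log q)$, and $t$ is given by Lemma~\ref{lem:hash}.
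\item $d=\log|\Omega|$, \ $n\ge g^8t$, \ and $\ell=\lceil5g^2\sqrt{dn}\,\rceil$.
\end{enumerate}
All of these, together with $1/\eps$ and $1/\eta$, are polylogarithmic. We identify $\Omega$ with $\F_2^d$. The algorithm appears in Figure~\ref{fig:alg}.

\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{0.93\textwidth}
\begin{enumerate}
\item Sample the $\chi_j$ and $P_j$ as in Lemma~\ref{lem:K}, and form $\Phi$.
\item Sample a $bn\times n$ matrix $F$ with independent entries $\pm(bn)^{-1/2}$. Call its row indices $\rho\in[bn]$ \emph{addresses}. Give address $\rho$ the seed $\sigma(\rho)=\rho\bmod t$.
\item Sample independent uniform $v_s(p)\in\F_2^d$ for $s\in[g]$ and $p\in[n]$. For each $s$, partition $\Omega\times[n]$ into the \emph{$s$-blocks} $\{(i+v_s(p),p):p\in[n]\}$, labelled by $i\in\Omega$.
\item Let $F_s:\R^{\Omega\times[n]}\to\R^{[bn]\times\Omega}$ apply $F$ to every $s$-block:
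\[
(F_sx)(\rho,i)=\sum_{p\in[n]}F(\rho,p)\,x(i+v_s(p),p).
\]
\item Let $\Pi$ be the permutation matrix that sends $(\rho,(j,r,a))$ to $(\rho,(j,r,\pi_{\sigma(\rho)}(a)))$.
\item Sample independent signs $\zeta_{s,r}$. Let $\Delta_s$ multiply coordinate $(j,r,a)\in\Omega$ by $\zeta_{s,r}$.
\item Put $A_s=(I_{bn}\otimes\Phi\Delta_s)\,\Pi F_s$. Output the matrix $A$ obtained by stacking $A_1,\dots,A_g$ vertically and dividing by $\sqrt g$.
\end{enumerate}
\end{minipage}}
\caption{Constructing a restricted isometry of order $k=\lfloor q^{5-\gamma}\rfloor$.}
\label{fig:alg}
\end{figure}

The matrix $A$ is rational, with $N=nJRq^7$ columns and $m=gbnq^7=N/L$ rows. Since $N=q^{7+o(1)}$, we have $L\ge(\log N)^c$ and $k\ge N^{5/7-\gamma}$ for large $q$. The algorithm runs in polynomial time and uses polylogarithmically many random bits.

Define
\[
\near_s=(\Pi F_s)^{\mathsf T}\big(I_{bn}\otimes\Delta_s\near\Delta_s\big)\Pi F_s,
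\qquad
\mathcal E_s=\Pi^{\mathsf T}\big(I_{bn}\otimes\Delta_s\far\Delta_s\big)\Pi .
\]
Then
\begin{equation}\label{eq:gram}
A^{\mathsf T}A=\frac1g\sum_{s=1}^g\Big(F_s^{\mathsf T}F_s+\near_s+F_s^{\mathsf T}\mathcal E_sF_s\Big).
\end{equation}
Besides (K), we need four conditions on the random choices.
\begin{description}
\item[(F1)] $\|F^{\mathsf T}F-I\|\le1/(4L)$. In particular, $\|F_s\|^2\le2$.
\item[(F2)] For all $B\subseteq[bn]$ and $T\subseteq[n]$ with $|T|\le\ell$, the submatrix $F_{B,T}$ satisfies
\[
\|F_{B,T}\|^2\le C_0\log(bn)\,\frac{|B|+\ell}{bn}.
\]
\item[(V)] $\big|\E_p(-1)^{\xi\cdot(v_s(p)+v_{s'}(p))}\big|\le\theta:=4\sqrt{d/n}$ for all $s\ne s'$ and $\xi\ne0$.
\item[(N)] $\big\|\frac1g\sum_s\near_s\big\|\le1/(4L)$.
\end{description}
The next lemma is a routine application of concentration inequalities and is proved in the appendix.

\begin{lemma}\label{lem:prob}
Conditions {\rm(F1)}, {\rm(F2)}, {\rm(V)} and {\rm(N)} all hold with probability $1-O(1/q)$.
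\end{lemma}

\subsection{Analysis}

Assume all five conditions. Fix a unit vector $x\in\R^{\Omega\times[n]}$ whose support $T$ has size at most $k$. We first peel off the coordinates that overload a block.

\begin{lemma}\label{lem:peel}
There are pairwise disjoint sets $T_1,\dots,T_g\subseteq T$ such that, for each $s$, every $s$-block contains at most $\ell$ points of $T\setminus T_s$.
\end{lemma}

\begin{proof}
Let $T'\subseteq T$ be nonempty. Call a block \emph{heavy} if it contains more than $\ell$ points of $T'$. Let $H_s$ be the set of labels of the heavy $s$-blocks, so that $|H_s|\le|T'|/\ell$.

For $s\ne s'$, the points lying in both a heavy $s$-block and a heavy $s'$-block correspond to the pairs $(i,p)$ with $i\in H_s$ and $i+v_s(p)+v_{s'}(p)\in H_{s'}$. By (V) and Fourier expansion, their number is at most
\[
n\left(\frac{|H_s||H_{s'}|}{2^d}+\theta\sqrt{|H_s||H_{s'}|}\right)\le\frac{2\theta n|T'|}{\ell},
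\]
where we used $k/2^d\le q^{-2}\le\theta$. There are fewer than $g^2/2$ pairs $\{s,s'\}$, and $\ell>g^2\theta n$. So some point of $T'$ lies in at most one heavy block.

Start with $T'=T$ and repeatedly remove such a point. If it lies in a heavy $s$-block at the time of its removal, put it in $T_s$. Now take any $s$-block that meets $T\setminus T_s$, and consider the first of those points to be removed. At that time the block was not heavy, and it still contained all its points of $T\setminus T_s$.
\end{proof}

Next we show that almost all of the remaining mass is sent to addresses whose seeds balance it.

\begin{lemma}\label{lem:split}
For each $s$ we can write $F_sx=u_s+e_s$ so that the following hold.
\begin{enumerate}
\item[(a)] At each address, $u_s$ and $e_s$ are supported on a common set of at most $k$ labels.
\item[(b)] $\|u_s\|\le\sqrt2$ and $\|e_s\|^2\le4\|x_{T_s}\|^2+2/g$.
\item[(c)] $\Pi u_s$ is a sum of polylogarithmically many vectors. Each lives at a single address and a single pair $(j,r)$, and for some $\nu\le k$ it has $\nu$-balanced support and entries at most $2\nu^{-1/2}$ in absolute value.
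\end{enumerate}
\end{lemma}

\begin{proof}
Let $x^i\in\R^n$ be the restriction of $x_{T\setminus T_s}$ to the $s$-block with label $i$, and put $\omega_i=\|x^i\|^2$. Each $x^i$ has at most $\ell$ nonzero entries, and at most $k$ of the $\omega_i$ are nonzero.

Discard the labels with $\omega_i\le1/(4gk)$. The vectors $Fx^i$ for these labels have total squared norm at most $1/(2g)$. Divide the other labels into $O(\log q)$ levels
\[
I^h=\{i:\ 2^{-h-1}<\omega_i\le2^{-h}\},\qquad\nu_h=|I^h|\le\min(k,2^{h+1}).
\]
For each nonempty level and each $(j,r)$, apply Lemma~\ref{lem:hash} with $\nu=\nu_h$ to the labels of that level whose first two components are $(j,r)$. For a label $i$, let $B_i$ be the set of addresses $\rho$ for which $i$ is omitted from the subset belonging to the seed $\sigma(\rho)$. Since $t$ divides $bn$,
\[
\sum_{i\in I^h}|B_i|\le\eta\,bn\,|I^h| .
\]

Set $u_s(\rho,i)=(Fx^i)(\rho)$ if $i$ was not discarded and $\rho\notin B_i$, and $u_s(\rho,i)=0$ otherwise. Let $e_s=F_sx-u_s$. Part (a) and the bound on $\|u_s\|$ are immediate. For $i\in I^h$ we have $|u_s(\rho,i)|^2\le2\omega_i\le4/\nu_h$, so splitting by address, level and $(j,r)$ gives (c).

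Within a level, the $\omega_i$ differ by a factor of at most two. So (F2) gives
\[
\sum_h\sum_{i\in I^h}\|(Fx^i)_{B_i}\|^2\le C_0\log(bn)\Big(2\eta+\frac\ell n\Big)\le\frac1{2g}.
\]
The last step holds for large $q$, because $\log(bn)=O(\log\log q)$, $\eta=1/(g\log q)$, $\ell/n=O(\sqrt{\log q}/g^2)$ and $g\ge\log q$. Together with the discarded labels, this shows that $\|F_sx_{T\setminus T_s}-u_s\|^2\le1/g$. Adding $F_sx_{T_s}$, whose squared norm is at most $2\|x_{T_s}\|^2$, completes the proof of (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:K} and~\ref{lem:prob}, the five conditions hold with probability $1-N^{-\Omega(1)}$. By \eqref{eq:gram}, (F1) and (N),
\[
\big|\|Ax\|^2-1\big|\le\frac1{2L}+\frac1g\sum_s\big|(F_sx)^{\mathsf T}\mathcal E_sF_sx\big| .
\]
Using Lemma~\ref{lem:split}, write
\[
(F_sx)^{\mathsf T}\mathcal E_sF_sx=(u_s+2e_s)^{\mathsf T}\mathcal E_su_s+e_s^{\mathsf T}\mathcal E_se_s .
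\]

Consider the first term. The vector $u_s+2e_s=2F_sx-u_s$ has norm at most $5$ and has at most $k$ nonzero entries at each address. Split $\Pi u_s$ as in part (c), and split $\far$ into its blocks. The signs in $\Delta_s$ change neither supports nor magnitudes, so Lemma~\ref{lem:four} bounds each resulting term by $10q^{-\gamma/8}$. There are polylogarithmically many terms, so their sum is at most $1/(4L)$ in absolute value for large $q$.

For the second term, apply Lemma~\ref{lem:frame} at each address to get $|e_s^{\mathsf T}\mathcal E_se_s|\le\eps JR\|e_s\|^2$. The sets $T_s$ are disjoint, so $\sum_s\|e_s\|^2\le6$ by part (b). Therefore
\[
\frac1g\sum_s|e_s^{\mathsf T}\mathcal E_se_s|\le\frac{6\eps JR}g=6\eps bL<\frac1{4L}.
\]
Altogether $\big|\|Ax\|^2-1\big|\le1/L$. Thus $A$ has the $(k,1/L)$-RIP.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
The analysis used only the five conditions. Conditions (K), (V), (F1) and (N) can be checked in time $N^{O(1)}$, the last two by testing rational matrices for positive semidefiniteness. Condition (F2) can be checked in time $2^{O(bn)}$ by examining every submatrix. There are $\exp((\log N)^{O(1)})$ strings of random bits. Try them in order, and output the matrix given by the first string that passes.
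\end{proof}

\section{Application to Sparse Recovery}\label{sec:app}

Cand\`es \cite{Can08} proved the following. Suppose that $A$ has the $(2k',\delta)$-RIP with $\delta<\sqrt2-1$, and that $\|y-Ax\|\le\beta$. Then every minimizer $\hat x$ of $\|z\|_1$ subject to $\|y-Az\|\le\beta$ satisfies
\begin{equation}\label{eq:candes}
\|\hat x-x\|\le C_\delta\Big(\frac1{\sqrt{k'}}\min_{|S|\le k'}\|x-x_S\|_1+\beta\Big),
\end{equation}
where $C_\delta$ depends only on $\delta$. Combining this with Theorem~\ref{thm:det} gives the next statement.

\begin{corollary}
For all fixed $\gamma\in(0,1)$ and $c\ge1$, and for infinitely many $N$, one can deterministically construct in quasi-polynomial time a matrix with $N$ columns and at most $N/(\log N)^c$ rows for which \eqref{eq:candes} holds for all $x$, with $k'\ge N^{5/7-\gamma}$ and an absolute constant.
\end{corollary}

\section{Some Examples}\label{sec:ex}

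The first example explains why we take $|Z||W|>k$.

\begin{examp}
Suppose that $A$ has the $(k,\delta)$-RIP and that a row $a$ has at most $k$ nonzero entries. Testing with $x=a$ gives $\|a\|^2\le1+\delta$. Such rows contribute at most $(1+\delta)m$ to the squared Frobenius norm of $A$, which is at least $(1-\delta)N$. So when $m/N\to0$, almost all the mass of $A$ lies in rows with more than $k$ nonzero entries. Smaller sets $Z$ and $W$ would make our rows too sparse.
\end{examp}

The second shows that $\Phi$ alone is far from being a restricted isometry.

\begin{examp}
Let $r$ and $r'$ differ only in the index $\lambda$ of the last step of Lemma~\ref{lem:weak} for $W$. Every column of $U_{j,r'}U_{j,r}$ then has at most $q^{3\alpha}$ nonzero entries. Place a standard basis vector $f$ at $(j,r)$, and place $-U_{j,r'}U_{j,r}f$ at $(j,r')$. This vector lies in the kernel of $\Phi$ and has at most $1+q^{3\alpha}$ nonzero entries. Such interactions belong to $\near$, and they are removed by averaging over the signs $\Delta_s$.
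\end{examp}

\appendix
\section{Appendix}

\subsection{Missing proofs from Section~\ref{sec:prelim}}

\begin{proof}[Proof of Claim~\ref{cl:spread}]
Every $h$-spread distribution is a convex combination of uniform distributions on sets of size $2^h$. The distance to a convex set is a convex function, so it suffices to treat the uniform distribution on one such set $S$. Keep one preimage of each value in $\Gamma_\tau(S)$, and send the other points of $S$ to distinct unused values. This is possible because $e'\ge h$. The resulting distribution is $h$-spread, and the mass moved is $1-|\Gamma_\tau(S)|/2^h$. By Fact~\ref{fact:guv}, its average is at most $\eta$.
\end{proof}

\subsection{Missing proofs from Section~\ref{sec:construction}}

\begin{proof}[Proof of Lemma~\ref{lem:prob}]
By \cite[Theorem 5.39]{Ver12}, there are absolute constants $C',c'>0$ such that an $a\times a'$ matrix $G$ of independent signs satisfies
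\[
\sqrt a-C'\sqrt{a'}-u\le\|Gf\|\le\sqrt a+C'\sqrt{a'}+u\qquad\text{for all unit vectors }f,
\]
except with probability $2e^{-c'u^2}$.

Take $a=bn$, $a'=n$ and $u=\sqrt n$. This gives $\|F^{\mathsf T}F-I\|=O(b^{-1/2})$, and hence (F1), except with probability $2e^{-c'n}$.

For (F2) we may assume $|T|=\ell$. Take $u^2$ to be a large constant times $(|B|+\ell)\log(bn)$. A given pair $(B,T)$ then fails with probability at most $2(bn)^{-3(|B|+\ell)}$. There are at most $(bn)^{|B|+\ell}$ pairs with a given value of $|B|$, so the total failure probability is at most $4\cdot2^{-\ell}$.

For (V), fix $s\ne s'$ and $\xi\ne0$. The $n$ signs being averaged are independent and uniform. By Hoeffding's inequality the condition fails with probability at most $2e^{-8d}$. Take a union bound over at most $g^22^d$ choices.

For (N), fix all random choices except the $\zeta_{s,r}$, and assume (F1). The matrices $\near_s$ are independent and have norm at most $2R$. They have mean zero, because every block of $\near$ has $r\ne r'$. The matrix Hoeffding inequality \cite[Theorem 1.3]{Tropp12} says that a sum of $g$ independent, mean-zero, symmetric $N\times N$ matrices of norm at most $\beta$ has norm at least $u$ with probability at most $2N\exp(-u^2/(8g\beta^2))$. With $\beta=2R$ and $u=g/(4L)$, this is $2N\exp(-g/(512R^2L^2))$.

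Since $n$, $\ell$ and $d$ are at least $\log q$, and $g\ge C_1R^2L^2\log q$, each of these failure probabilities is $O(1/q)$. For the first one, note that $n\ge(\log q)^8$.
\end{proof}

\end{document}
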